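\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\D}{\nabla}
\newcommand{\vp}{\varphi}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\tr}{\operatorname{tr}}

\title[Extinction at a Round Point]{Asymptotic Behavior of Log-concave Solutions of the Heat Equation with Strong Absorption: Extinction at a Round Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the extinction of solutions of
$$u_t=\Delta u-u^q\chi_{\{u>0\}},\qquad 0\le q<1,$$
in $\R^n$, or in a smooth bounded convex domain with zero boundary values. The case $q=0$ is the parabolic obstacle problem. We prove that, in every dimension and for every integrable log-concave initial datum, the set $\{u(\cdot,t)>0\}$ shrinks to a single point and becomes round. If $T$ is the extinction time, its radius is asymptotic to $2\sqrt{(T-t)\log|\log(T-t)|}$ for $q=0$ and to $2\sqrt{\frac{q}{1-q}(T-t)|\log(T-t)|}$ for $0<q<1$. Neither symmetry nor monotonicity in time is assumed.
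\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the last moments of the nonnegative solution $u$ of
\begin{equation}\label{eq}
\begin{cases}
u_t=\Delta u-u^q&\text{in }\Omega\times(0,\infty),\\
u=0&\text{on }\p\Omega\times(0,\infty),\\
u(\cdot,0)=u_0&\text{in }\Omega,
\end{cases}
\end{equation}
where $0\le q<1$ and $u^0$ stands for $\chi_{\{u>0\}}$. The solution becomes identically zero at a finite time $T$. We show that if $\Omega$ is convex and $u_0$ is log-concave, then the positivity set of $u(\cdot,t)$ is asymptotic, as $t\to T$, to a ball with a fixed center $a\in\Omega$ and with radius
\begin{equation}\label{radius}
r(t)=\begin{cases}
2\sqrt{\frac{q}{1-q}\,(T-t)\,|\log(T-t)|}&\text{if }0<q<1,\\[4pt]
2\sqrt{(T-t)\,\log|\log(T-t)|}&\text{if }q=0.
\end{cases}
\end{equation}
Moreover,
\begin{equation}\label{limit}
\frac{u(a+r(t)z,t)^{1-q}}{(1-q)(T-t)}\longrightarrow(1-|z|^2)_+\qquad\text{uniformly for }z\in\R^n.
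\end{equation}
This is Theorem \ref{main}. It is the counterpart for \eqref{eq} of Huisken's theorem \cite{H} that convex hypersurfaces moving by mean curvature contract to round points.

For $0<q<1$, the behavior near extinction was studied by Friedman and Herrero \cite{FH}, who obtained single point extinction for a class of symmetric data. In one dimension, Herrero and Vel\'azquez \cite{HV1} found \eqref{radius} and \eqref{limit} for even data with a single maximum, and Chen, Matano and Mimura \cite{CMM} proved that there are finitely many extinction points.

For $q=0$, \eqref{eq} is the model of Crank and Gupta \cite{CG} for the consumption of oxygen in tissue. When $u_t\le0$, it is also the integrated form of the supercooled Stefan problem. For that problem the iterated logarithm was discovered in one dimension in \cite{HV2}, together with other, degenerate, behaviors. Engelstein, Kim and Munoz \cite{EKM} recently developed a regularity theory in all dimensions. They sort the points with blow-up $(T-t)_+$ by the degree of a second blow-up and give radial examples of degree two. They also point out that in degree two the convergence is so slow that even the uniqueness of the second blow-up is difficult.

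To our knowledge, it has been open for $n\geq2$ whether convexity, without symmetry, forces extinction at one point, and what the final shape and rate are. The constants in \eqref{radius} are those of \cite{HV1,HV2}. What we prove is that they govern every log-concave solution in every direction, so that cylindrical, ellipsoidal and degenerate behaviors never occur. For the related flame propagation problem, even the roundness of convex self-similar solutions is posed as an open problem in \cite{LMZ}.

\subsection{}
The following hypotheses are in force throughout, with $n\geq 1$ and $0\le q<1$.

$(H1)$ $\Omega=\R^n$, or $\Omega\subset\R^n$ is a bounded convex domain with smooth boundary.

$(H2)$ $u_0\ge0$ is log-concave in $\Omega$, and $0<\int_\Omega u_0<\infty$.

\noindent We allow $\log u_0=-\infty$, and we extend all functions by zero outside $\Omega$. A function satisfying $(H2)$ is bounded and tends to zero at infinity. Examples are Gaussians, the characteristic function of any convex body in $\overline\Omega$ and, in a bounded domain, positive constants and the first Dirichlet eigenfunction.

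\subsection{}
After the parabolic rescaling \eqref{w}, the solution converges to the constant $1$. The shape of the positivity set is determined by the next term of the expansion, a quadratic form $\al(\tau)$ which tends to zero. Such expansions are familiar from blow-up problems \cite{FK,FL,MZ}. Two difficulties have to be overcome here.
\begin{enumerate}[(i)]
\item An expansion of the solution itself has errors measured by the largest eigenvalue of $\al$, so it does not exclude that some direction is much flatter than the others. We expand each directional derivative separately, with an error relative to its own size (Proposition \ref{modes}). This is possible because the strict log-concavity of the solution decays more slowly than any exponential (Lemma \ref{strict}).
\item For $q=0$ the equation for $\al$ has no quadratic term. It is driven by an exponentially small flux through the distant free boundary. We bound each component of the normal to the free boundary by the corresponding directional derivative (Lemma \ref{normal}), and deduce that the flux acts essentially only on the largest eigenvalues of $\al$. This equalizes the eigenvalues.
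\end{enumerate}

\subsection{}
Section \ref{s2} lists the known facts that we use. In Section \ref{s3} we find the extinction rate and the limit of the rescaled solution. Section \ref{s4} derives the quadratic approximation from log-concavity. In Section \ref{s5} we determine $\al$, first for $0<q<1$ and then for $q=0$, and prove the main theorem.

\medskip
\noindent\textbf{Notations.}

$\bullet$ $\be=\frac1{1-q}$, $\ \gamma=\be q=\be-1$ and $\kappa=(1-q)^\be$.

$\bullet$ $S(t)$ is the Dirichlet heat semigroup of $\Omega$, and $\Phi_t(z)=(z^{1-q}-(1-q)t)_+^\be$ is the flow of $z'=-z^q$.

$\bullet$ $L=\Delta-\frac12y\cdot\D$, $\ \rho(y)=(4\pi)^{-n/2}e^{-|y|^2/4}$ and $d\mu=\rho\,dy$. The norm of $L^2(\mu)$ is $\|\cdot\|$.

$\bullet$ $e$ in a subscript or a product denotes a unit vector. For a matrix $A$, $|A|$ is the operator norm and $A(y,y)=Ay\cdot y$.

$\bullet$ Constants $c,C>0$ may depend on the solution. These constants, and all terms $o(\cdot)$ as $\tau\to\infty$, are uniform in the unit vector $e$.

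\section{Preliminaries}\label{s2}

We collect the standard results needed below.
\begin{enumerate}
\item{[{\it Existence and regularity}]} Problem \eqref{eq} is the $L^2(\Omega)$ gradient flow of the convex functional $\int\frac12|\D u|^2+\frac{1}{1+q}|u|^{1+q}$. It has a unique solution, and the comparison principle holds. In particular $0\le u(\cdot,t)\le\Phi_t(\sup u_0)$, so that $0<T<\infty$. Since $u_t-\Delta u$ is bounded, the local $W^{2,1}_p$ estimates hold up to $\p\Omega$ for $t>0$ and all $p<\infty$, see \cite{Lb}. Hence $u$ and $\D u$ are locally H\"older continuous, $\D u=0$ at interior zeros of $u$, and $u$ is smooth where it is positive. Locally uniform limits of solutions are solutions. (For $q=0$, recall that $u_t-\Delta u=0$ a.e.\ on $\{u=0\}$.)

\item{[{\it Product formula}]} Trotter's formula holds for the gradient flow of the sum of two lower semicontinuous convex functionals with dense common domain \cite{KM}. Thus
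$$u(\cdot,t+s)=\lim_{k\to\infty}\big(S(s/k)\circ\Phi_{s/k}\big)^ku(\cdot,t)\quad\text{in }L^2(\Omega).$$

\item{[{\it Log-concavity}]} In a convex domain, $S(t)$ preserves log-concavity \cite{BL}.

\item{[{\it Harnack inequality}]} For bounded $g\ge0$ and $0<s\le s_0(\Omega)$,
\begin{equation}\label{harnack}
\sup S(s)g\le C(\Omega)\sup S(2s)g.
\end{equation}
In $\R^n$ the heat kernel gives this with $C=2^{n/2}$. In a bounded domain it follows from the interior Harnack inequality and, near $\p\Omega$, from the Carleson estimate \cite{S}.

\item{[{\it Ornstein--Uhlenbeck semigroup}]} The operator $L$ is self-adjoint in $L^2(\mu)$. It acts as $-k/2$ on the Hermite polynomials of degree $k$, and $\Pi_k$ denotes the orthogonal projection onto them. Its semigroup is
$$P_sg(y)=\int g\big(e^{-s/2}y+\sqrt{1-e^{-s}}\,\xi\big)\,d\mu(\xi).$$
Nelson's inequality \cite{N} gives $\|P_1g\|_{L^3(\mu)}\le\|g\|$, and the Cauchy--Schwarz inequality gives
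\begin{equation}\label{mehler}
|P_sg(y)|\le C(n,K)\|g\|\qquad\text{for }s\ge1,\ |y|\le Ke^{s/2}.
\end{equation}
\end{enumerate}

\section{Extinction rate and rescaled flow}\label{s3}

\subsection{Basic estimates}
The use of a product formula to propagate log-concavity goes back to \cite{BL,Li}. Here it also gives two-sided bounds.

\begin{lemma}[Log-concavity]\label{logc}
The function $u(\cdot,t)$ is log-concave for every $t>0$. For $t\ge0$ and $s>0$,
\begin{equation}\label{sandwich}
\Phi_s\big(S(s)u(\cdot,t)\big)\le u(\cdot,t+s)\le S(s)\Phi_s\big(u(\cdot,t)\big).
\end{equation}
\end{lemma}

\begin{proof}
The function $\ell\mapsto\log\Phi_s(e^\ell)=\be\log(e^{(1-q)\ell}-(1-q)s)_+$ is concave and nondecreasing. So $\Phi_s$ preserves log-concavity, as does $S(s)$. A continuous a.e.\ limit of log-concave functions is log-concave, and the product formula gives the first claim.

The function $\Phi_s$ is convex and nondecreasing, and $\Phi_s(0)=0$. By Jensen's inequality, $\Phi_h(S(h)g)\le S(h)\Phi_h(g)$. We obtain \eqref{sandwich} by moving all factors $\Phi_{s/k}$ in the product formula to the left, or all of them to the right.
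\end{proof}

\begin{lemma}[Nondegeneracy]\label{nondeg}
There is $c_0=c_0(n,q)>0$ with the following property. If $t_0>r^2$ and $u\le c_0r^{2\be}$ in $B_r(x_0)\times[t_0-r^2,t_0]$, then $u(x_0,t_0)=0$.
\end{lemma}

\begin{proof}
Let $b=\big(c(|x-x_0|^2+t_0-t)\big)^\be$ with $c^{-1}=\be(2n+4\be-3)$. Then $b_t-\Delta b\ge-b^q$. With $c_0=c^\be$ we have $u\le b$ on the parabolic boundary of $(B_r(x_0)\cap\Omega)\times(t_0-r^2,t_0]$. Hence $u(x_0,t_0)\le b(x_0,t_0)=0$.
\end{proof}

If $\Omega=\R^n$, then $u\le S(t)u_0\to0$ as $|x|\to\infty$, uniformly for $t\le T$. So Lemma \ref{nondeg} shows that the sets $\{u(\cdot,t)>0\}$, $T/2\le t<T$, lie in a fixed ball. We call $a\in\overline\Omega$ an \emph{extinction point} if there are $x_k\to a$ and $t_k\to T$ with $u(x_k,t_k)>0$. By compactness, extinction points exist.

\begin{lemma}[Extinction rate]\label{rate}
We have $u(\cdot,t)\le C(T-t)^\be$ for $t<T$ close to $T$.
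\end{lemma}

\begin{proof}
Put $s=T-t$ and $g=u(\cdot,T-2s)$. Since $u(\cdot,T)=0$, the lower bound in \eqref{sandwich} gives $S(2s)g\le\kappa(2s)^\be$. As $u(\cdot,t)\le S(s)g$, the claim follows from \eqref{harnack}.
\end{proof}

\subsection{Asymptotic behavior}
For an extinction point $a$ we set
\begin{equation}\label{w}
w(y,\tau)=\frac{u(a+y\sqrt{T-t},\,t)}{\kappa(T-t)^\be},\qquad\tau=-\log(T-t).
\end{equation}
Then
\begin{equation}\label{weq}
w_\tau=Lw+\be(w-w^q)\qquad\text{in }\Omega_\tau=e^{\tau/2}(\Omega-a).
\end{equation}
By Lemma \ref{rate} and the local estimates, $w$ and $\D w$ are bounded for large $\tau$. We first classify the possible stationary limits.

\begin{lemma}\label{liouville}
Let $G$ be $\R^n$ or an open half-space with $0\in\p G$. Let $W\ge0$ be a bounded Lipschitz solution of $LW+\be(W-W^q)=0$ in $G$ with $W=0$ on $\p G$. Then either $W\equiv0$, or $G=\R^n$ and $W\equiv1$.
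\end{lemma}

\begin{proof}
Suppose $W\not\equiv0$ and let $D$ be a component of $\{W>0\}$. By elliptic regularity $W\in C^1(\overline G)$. So $H=\be W-\frac12y\cdot\D W$ is continuous, grows at most linearly and vanishes on $\p D$. Put $V=\gamma(W^{q-1}-1)\ge-\gamma$ and $g=W^q$. Differentiating the equation, we find in $D$
$$LH=VH,\qquad Lg=Vg-q(1-q)\frac{|\D W|^2}{W^2}\,g.$$
Let $\delta>0$, $h=(\pm H-\delta)_+$ and $\eta=\zeta h$, where $\zeta\in C_c^\infty(\R^n)$ and $0\le\zeta\le1$. Then $\eta|_D$ has compact support in $D$. We test the equation for $g$ with $\eta^2/g$ and the equation for $H$ with $\pm\zeta^2h$. This gives
\begin{align*}
\int_D\Big(g^2\Big|\D\frac\eta g\Big|^2+q(1-q)\frac{|\D W|^2}{W^2}\eta^2\Big)d\mu
&=\int_D(|\D\eta|^2+V\eta^2)\,d\mu\\
&=\int_D(h^2|\D\zeta|^2-\delta V\zeta^2h)\,d\mu\\
&\le\int_D(H^2|\D\zeta|^2+\gamma\delta|H|)\,d\mu.
\end{align*}
Let $\zeta\uparrow1$ and $\delta\downarrow0$. By Fatou's lemma, $H=c_1g$ in $D$ for a constant $c_1$, and $qH\D W=0$ in $D$.

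If $c_1=0$, then $W(sy)=s^{2\be}W(y)$ for $y\in D$ and $s\ge1$, which contradicts boundedness. So $c_1\ne0$. If $q>0$, it follows that $W$ is constant in $D$, and hence $D=\R^n$. If $q=0$, then $H=c_1\neq0$ in $D$, so again $D=\R^n$. In this case $W-c_1$ is bounded and homogeneous of degree two, so it vanishes. In both cases $W$ is a positive constant, and the equation gives $W\equiv1$.
\end{proof}

\begin{proposition}\label{conv}
Every extinction point $a$ lies in $\Omega$, and $w(\cdot,\tau)\to1$ in $C^2_{loc}(\R^n)$ as $\tau\to\infty$.
\end{proposition}

\begin{proof}
We use the energy of Giga and Kohn \cite{GK},
$$E(\tau)=\int_{\Omega_\tau}\Big(\frac12|\D w|^2-\frac\be2w^2+\frac{\be}{1+q}w^{1+q}\Big)d\mu.$$
It is bounded for large $\tau$ and satisfies
$$E'=-\int_{\Omega_\tau}w_\tau^2\,d\mu-\frac14\int_{\p\Omega_\tau}(y\cdot\nu)|\D w|^2\rho\,dS,$$
where $\nu$ is the outer normal. By convexity $y\cdot\nu\ge0$, so $\int^\infty\!\int w_\tau^2\,d\mu\,d\tau<\infty$. Thus every sequence $\tau_j\to\infty$ has a subsequence along which $w$ converges locally uniformly to a function $W$ as in Lemma \ref{liouville}. Here $G$ is a half-space if $a\in\p\Omega$. Since $w(0,\tau)$ is continuous, either $w\to0$, or $a\in\Omega$ and $w\to1$. In the second case Schauder estimates give convergence in $C^2_{loc}$.

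Suppose that $w\to0$, and put $\sigma=T-t$. After time $t$, the solution lies below the solution of the heat equation in $\R^n$ with datum $u(\cdot,t)$. As $w$ is bounded, this gives $u=o(\sigma^\be)$ in $B_{2\sqrt\sigma}(a)\times[t,T]$ as $\sigma\to0$. For small $\sigma$, Lemma \ref{nondeg} with $r^2=\sigma/2$ shows that $u=0$ in $B_{\sqrt\sigma}(a)\times[T-\sigma/2,T]$. This is impossible at an extinction point.
\end{proof}

In particular, $u$ vanishes near $\p\Omega$ for $t$ close to $T$. From now on we fix an extinction point $a$ and consider only large $\tau$. Then \eqref{weq} holds in all of $\R^n$, and
$$D(\tau)=\{w(\cdot,\tau)>0\}$$
is a bounded open convex set containing the origin.

\section{Log-concavity and the quadratic term}\label{s4}

Let $\vp=w-1$, $\psi_e=\p_ew$ and $N(w)=\be(w-w^q)-(w-1)$. Then
\begin{equation}\label{lin}
\begin{aligned}
\vp_\tau&=(L+1)\vp+N(w)&&\text{in }\R^n,\\
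(\psi_e)_\tau&=(L+\tfrac12)\psi_e+N'(w)\psi_e&&\text{in }\{w>0\},
\end{aligned}
\end{equation}
where $|N(w)|\le C\vp^2$ and $N'(w)=\gamma(1-w^{q-1})\le\gamma$. The function $\psi_e$ is continuous and vanishes on $\{w=0\}$. Hence the maximum principle gives, for $s\ge0$,
\begin{equation}\label{dom}
|\vp(\tau+s)|\le e^{Cs}P_s|\vp(\tau)|,\qquad|\psi_e(\tau+s)|\le e^{(\gamma+\frac12)s}P_s|\psi_e(\tau)|.
\end{equation}

\subsection{Strict log-concavity}
We apply the maximum principle to second derivatives of the logarithm, as in \cite{LV,KL}, and keep track of the rate.

\begin{lemma}[Strict log-concavity]\label{strict}
For every $\e>0$ there is $c_\e>0$ such that, for large $\tau$,
$$D^2\log w\le-c_\e e^{-\e\tau}I\ \text{ in }B_1,\qquad\|\vp(\tau)\|\ge c_\e e^{-\e\tau},\qquad\|\psi_e(\tau)\|\ge c_\e e^{-\e\tau}.$$
\end{lemma}

\begin{proof}
In $\{w>0\}$, let $\ell=\log w$, $A=-D^2\ell\ge0$ and $z=A(e,e)$. We differentiate $\ell_\tau=L\ell+|\D\ell|^2+\be(1-w^{q-1})$ twice and use $|Ae|^2\le|A|z$:
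\begin{equation}\label{zeq}
\begin{aligned}
z_\tau&=Lz+2\D\ell\cdot\D z+(w^{q-1}-1)z-2|Ae|^2+(1-q)w^{q-1}(\p_e\ell)^2\\
&\ge Lz+2\D\ell\cdot\D z-\big(|1-w^{q-1}|+2|A|\big)z.
\end{aligned}
\end{equation}
If $z(\cdot,\tau)$ vanished at a point of $D(\tau)$, it would vanish in all of $D(\tau)$ by the strong maximum principle. Then $\ell$ would be affine on each chord of $D(\tau)$ parallel to $e$, although $\ell\to-\infty$ at its ends. So $A$ is positive definite.

The first Dirichlet eigenvalue $\lambda_K$ of $-L$ in $B_K$ tends to zero as $K\to\infty$. Fix $K\ge2$ with $\lambda_K\le\e/4$, and let $\zeta>0$ be the eigenfunction. Then
$$L\zeta^2+2\D\ell\cdot\D\zeta^2=-2\lambda_K\zeta^2+2|\D\zeta|^2+4\zeta\D\ell\cdot\D\zeta\ge-2(\lambda_K+|\D\ell|^2)\zeta^2.$$
By Proposition \ref{conv} there is $\tau_1$ such that $w\ge\frac12$ and
$$2|\D\ell|^2+|1-w^{q-1}|+2|A|\le\e/2\qquad\text{in }\overline B_K\times[\tau_1,\infty).$$
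In this set $c\,e^{-\e\tau}\zeta^2$ is a subsolution of the linear inequality \eqref{zeq}. For a small $c$, independent of the direction, it lies below $z$ on the parabolic boundary. This proves the first estimate.

Fix $0\le\theta\in C_c^\infty(B_1)$ with $\int\theta\,dy=1$. Then
\begin{equation}\label{bump}
c\,e^{-\e\tau}\le\int z\theta\,dy=\int\frac{\psi_e}{w}\,\p_e\theta\,dy=-\int\ell\,\p_e^2\theta\,dy.
\end{equation}
The last two integrals are at most $C\|\psi_e\|$ and $C\|\vp\|$, respectively.
\end{proof}

Part (ii) of the next proof is a discrete form of an ODE lemma from \cite{FK,MZ}. The uniformity in $e$ is essential for us.

\begin{proposition}\label{modes}
Let $(f,k)$ be $(\vp,2)$ or $(\psi_e,1)$. Then, uniformly in $e$,
\begin{equation}\label{neutral}
\|f(\tau)-\Pi_kf(\tau)\|=o(\|f(\tau)\|),\qquad\frac{\|f(\tau+1)\|}{\|f(\tau)\|}\to1.
\end{equation}
Moreover, there is $m\ge2$ such that, for large $\tau$,
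\begin{equation}\label{poly}
|f(y,\tau)|\le C\|f(\tau)\|(1+|y|)^m\qquad\text{for all }y\in\R^n.
\end{equation}
\end{proposition}

\begin{proof}
Put $F(\tau)=\|f(\tau)\|$. It is bounded, and it is positive by Lemma \ref{strict}.

(i) We claim that
\begin{equation}\label{step}
\|f(\tau+1)-e^{k/2}P_1f(\tau)\|=o(F(\tau)).
\end{equation}
Take any $\tau_j\to\infty$, with a direction $e_j$ that may depend on $j$. For $0\le s\le1$, set
$$f_j(s)=f(\tau_j+s)/F(\tau_j),\qquad d_j(s)=f_j(s)-e^{ks/2}P_sf_j(0).$$
By \eqref{dom}, $|f_j(s)|+|d_j(s)|\le CP_s|f_j(0)|$. So $f_j(s)$ and $d_j(s)$ are bounded in $L^2(\mu)$, and $d_j(1)$ is bounded in $L^3(\mu)$. By \eqref{lin} and Proposition \ref{conv}, $(\p_s-L-\frac k2)d_j\to0$ in $L^2(B_K\times(0,1))$ for every $K$.

Since $d_j(0)=0$, the local $W^{2,1}_2$ estimates show that a subsequence converges in $C([0,1];L^2_{loc})$. The limit $d$ belongs to $L^\infty(0,1;L^2(\mu))$ and solves $d_s=(L+\frac k2)d$ with $d(0)=0$. For a cutoff function $\zeta$ we have
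$$\frac{d}{ds}\|\zeta d\|^2\le k\|\zeta d\|^2+2\|d\,\D\zeta\|^2,$$
and letting $\zeta\uparrow1$ gives $d=0$. The $L^3(\mu)$ bound now implies $\|d_j(1)\|\to0$. This proves \eqref{step}.

(ii) Let $X_+$, $X_0$, $X_-$ be the norms of the projections of $f$ onto the Hermite polynomials of degree less than, equal to, and greater than $k$. Fix $0<\eta<1$ and put $\delta=\eta/100$. By \eqref{step} there is $\tau_1$, independent of $e$, such that for $\tau\ge\tau_1$
\begin{gather*}
X_+(\tau+1)\ge e^{1/2}X_+(\tau)-\delta F(\tau),\qquad|X_0(\tau+1)-X_0(\tau)|\le\delta F(\tau),\\
X_-(\tau+1)\le e^{-1/2}X_-(\tau)+\delta F(\tau).
\end{gather*}
Suppose that $X_+\ge\eta(X_0+X_-)$ at some $\tau\ge\tau_1$. Then $\delta F\le X_+/50$ at $\tau$, and so
$$X_+(\tau+1)\ge1.6\,X_+(\tau),\qquad\eta(X_0+X_-)(\tau+1)\le1.04\,X_+(\tau).$$
By induction $X_+(\tau+j)\to\infty$, which is impossible. Thus $X_+\le\eta(X_0+X_-)$ and $F\le2(X_0+X_-)$ for all $\tau\ge\tau_1$.

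If $X_-\le\eta X_0$ at $\tau\geq\tau_1$, then $X_-(\tau+1)\le0.65\,\eta X_0(\tau)$ and $X_0(\tau+1)\ge0.96\,X_0(\tau)$. So the same inequality holds at $\tau+1$. Consequently, if $X_->\eta X_0$ at $\tau$, this also holds at all times $\tau-j\ge\tau_1$, $j\in\mathbb N$. At each of these times $F\le4X_-/\eta$ and $X_-(\cdot+1)\le0.65\,X_-$. Therefore
$$F(\tau)\le C\eta^{-1}(0.65)^{\tau-\tau_1}.$$
By Lemma \ref{strict} with $\e=\frac14$, this fails beyond a time independent of $e$. Hence eventually $X_-\le\eta X_0$. As $\eta$ is arbitrary, \eqref{neutral} follows.

(iii) By \eqref{neutral} there is $\tau_2$ with $F(\tau-j)\le2^jF(\tau)$ whenever $j\in\mathbb N$ and $\tau-j\ge\tau_2$. Given $y$, let $j\ge1$ be the least integer with $|y|\le e^{j/2}$. If $\tau-j\ge\tau_2$, then \eqref{dom} and \eqref{mehler} give $|f(y,\tau)|\le Ce^{Cj}2^jF(\tau)$, which is \eqref{poly}. Otherwise $e^\tau\le C(1+|y|)^2$, and $|f|\le C\le Ce^\tau F(\tau)$ by Lemma \ref{strict}.
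\end{proof}

\subsection{Approximation by a paraboloid}
Define the symmetric matrix
$$\al(\tau)=-\frac1{8\be}\int w(y,\tau)\,(y\otimes y-2I)\,d\mu.$$
By Proposition \ref{conv}, $\al\to0$. Gaussian integration by parts gives
\begin{equation}\label{proj}
\Pi_2\vp=-\be\big(\al(y,y)-2\tr\al\big),\quad\int\psi_e\,y\,d\mu=-4\be\,\al e,\quad\Pi_1\psi_e=-2\be\,\al e\cdot y.
\end{equation}
So, by \eqref{neutral}, $\|\vp\|$ is comparable to $|\al|$, and $\|\psi_e\|$ is comparable to $|\al e|$. In particular $\al$ is invertible. If $\al e=\lambda e$, the middle integral containing $\psi_e$ in \eqref{bump} equals $2\be\lambda+o(|\lambda|)$. This integral is positive, so $\al$ is positive definite for large $\tau$. We write
$$0<\lambda(\tau)\le\Lambda(\tau)$$
for the least and the greatest eigenvalue of $\al(\tau)$.

By \eqref{lin} and \eqref{poly}, $\al$ is Lipschitz continuous and
\begin{equation}\label{ode}
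\al'=-\frac1{8\be}\int N(w)(y\otimes y-2I)\,d\mu,\qquad|\al'|\le C\Lambda^2.
\end{equation}
Thus $|(1/\Lambda)'|\le C$ and $1/\Lambda\le C\tau$. It follows that
\begin{equation}\label{slow}
\al(\tau')=\al(\tau)+o(\Lambda(\tau))\qquad\text{uniformly for }|\tau'-\tau|\le2\log\frac1{\Lambda(\tau)}.
\end{equation}

\begin{proposition}[Approximation]\label{profile}
Let $K>0$ and $0<\delta<1$. Uniformly for $|y|\le K\Lambda(\tau)^{-1/2}$,
\begin{equation}\label{parab}
w(y,\tau)=\big(1-\al(\tau)(y,y)\big)_+^\be+o(1).
\end{equation}
For large $\tau$, we have $w(y,\tau)=0$ at every such $y$ with $\al(\tau)(y,y)\ge1+\delta$.
\end{proposition}

\begin{proof}
(i) Near $T$ the function $u$ solves the Cauchy problem, so \eqref{sandwich} holds with the heat semigroup of $\R^n$. In the variables \eqref{w} it reads
\begin{equation}\label{sand2}
G_s\big(P_sw(\tau-s)\big)\le w(\tau)\le P_s\big[G_s(w(\tau-s))\big],
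\end{equation}
where $G_s(v)=\big(1+e^s(v^{1-q}-1)\big)_+^\be$.

Write $\Lambda=\Lambda(\tau)$, $\hat\al=\al(\tau)/\Lambda$ and $z=\sqrt\Lambda\,y$, so that $|z|\le K$. Fix $0<\e<1$, choose $s$ with $e^s=\e^2/\Lambda$, and put $g=\vp(\cdot,\tau-s)/\Lambda$. By Proposition \ref{modes}, \eqref{proj} and \eqref{slow},
$$\big\|g+\be\big(\hat\al(\cdot,\cdot)-2\tr\hat\al\big)\big\|\to0,\qquad|g(Y)|\le C(1+|Y|)^m.$$
We also have
$$G_s(1+\Lambda g)=\big(1+(1-q)\e^2g+O(\Lambda g^2)\big)_+^\be.$$
At the point $y$, the operator $P_s$ averages over $Y=z/\e+\sqrt{1-e^{-s}}\,\xi$. For fixed $\e$, each moment of $Y$ is bounded uniformly in $z$. By \eqref{mehler}, a function which tends to zero in $L^2(\mu)$ tends to zero in mean for the law of $Y$, again uniformly in $z$. So we may replace $g$ by the quadratic polynomial on both sides of \eqref{sand2}, at the cost of $o(1)$. The result is
\begin{align*}
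w(y,\tau)&\ge\big(1-\hat\al(z,z)\big)_+^\be-o(1),\\
w(y,\tau)&\le\int\big(1-\hat\al(z+\e\xi,z+\e\xi)+2\e^2\tr\hat\al\big)_+^\be\,d\mu(\xi)+o(1).
\end{align*}
Letting $\e\to0$ proves \eqref{parab}.

(ii) Let $\al(\tau)(y,y)\ge1+\delta$, $\sigma=T-t$, $x=a+y\sqrt\sigma$ and $r^2=\delta\sigma$. A point of $B_r(x)\times[t-r^2,t]$ has rescaled coordinates $(y',\tau')$ with
$$0\le\tau-\tau'\le\log(1+\delta),\qquad y'=e^{(\tau'-\tau)/2}y+O(1).$$
Hence $\al(\tau')(y',y')\ge1-o(1)$. By \eqref{parab}, $u=o(\sigma^\be)$ in this cylinder. Lemma \ref{nondeg} gives $u(x,t)=0$.
\end{proof}

\section{Extinction at a round point}\label{s5}

It remains to find the asymptotic behavior of $\al$.

\subsection{Case $0<q<1$}

\begin{proposition}\label{qpos}
If $0<q<1$, then $4\gamma\tau\,\al(\tau)\to I$.
\end{proposition}

\begin{proof}
(i) Fix a large $\tau$, and write $\al=\al(\tau)$, $\Lambda=\Lambda(\tau)$ and $M=\Lambda^{-1/(2m)}$. Let $\zeta$ be a standard cutoff function which equals $1$ on $B_M$ and is supported in $B_{2M}$. By \eqref{poly}, $|\vp|\le C\sqrt\Lambda$ in $B_{2M}\times[\tau,\tau+1]$. In this set $w>0$ and $N'(w)=q\vp+O(\vp^2)$. By \eqref{dom}, $\|\psi_e\|\le C|\al e|$ on $[\tau,\tau+1]$.

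We test the equation for $\psi_e$ with $\zeta y$ and use $(L+\frac12)y=0$. All terms produced by the cutoff are supported in $\{|y|\ge M\}$, so they are at most $C\exp(-cM^2)|\al e|=o(\Lambda)|\al e|$. By \eqref{proj}, for $0\le s\le1$,
$$\al(\tau+s)e-\al e=-\frac1{4\be}\int_\tau^{\tau+s}\!\!\int N'(w)\,\psi_e\,\zeta y\,d\mu\,d\tau'+o(\Lambda)|\al e|.$$
This shows first that $\al(\tau+s)e=\al e+O(\Lambda)|\al e|$. Next, \eqref{neutral}, \eqref{poly} and interpolation give $\|\vp-\Pi_2\vp\|_{L^4(\mu)}=o(\Lambda)$, while $\|\psi_e-\Pi_1\psi_e\|=o(|\al e|)$. By H\"older's inequality, the inner integral equals, up to $o(\Lambda)|\al e|$,
$$2q\be^2\int\big(\al(y,y)-2\tr\al\big)(\al e\cdot y)\,y\,d\mu=16q\be^2\al^2e.$$
Thus $\al(\tau+1)e=\al e-4\gamma\al^2e+o(\Lambda)|\al e|$ for all $e$. Equivalently,
\begin{equation}\label{riccati}
\al(\tau+1)=(I-4\gamma\al+B)\,\al\qquad\text{with }|B|=o(\Lambda).
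\end{equation}

(ii) From \eqref{riccati} we get $\Lambda(\tau+1)=\Lambda-4\gamma\Lambda^2+o(\Lambda^2)$. Hence $1/\Lambda(\tau+1)-1/\Lambda(\tau)\to4\gamma$, and $4\gamma\tau\Lambda(\tau)\to1$. Inverting \eqref{riccati}, we find
\begin{equation}\label{inverse}
\al(\tau+1)^{-1}=\al^{-1}+4\gamma I+o(\Lambda/\lambda).
\end{equation}
So $X=1/\lambda=|\al^{-1}|$ satisfies $X(\tau+1)\le(1+\frac1{2\tau})X(\tau)+4\gamma$ for large $\tau$. By induction $X\le C\tau$, that is, $\Lambda/\lambda$ is bounded. Now \eqref{inverse} says that $\al(\tau+1)^{-1}-\al(\tau)^{-1}\to4\gamma I$, and the result follows.
\end{proof}

\subsection{Case $q=0$}
Here $\be=1$, $\gamma=0$ and $N(w)=\chi_{\{w=0\}}$. Let $\nu$ be the outer normal of the convex set $D(\tau)$, which exists a.e.\ on its boundary. By the divergence theorem, \eqref{ode} becomes
\begin{equation}\label{flux}
\al'e=-\frac14\int_{\p D(\tau)}(\nu\cdot e)\,y\,\rho\,dS.
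\end{equation}
We estimate $\nu\cdot e$ by combining log-concavity with Caffarelli's argument for directional monotonicity \cite{C}.

\begin{lemma}[Estimate of the normal]\label{normal}
Let $\tau$ be large, and let $\nu$ be an outer normal to $D(\tau)$ at $y_0\in\p D(\tau)$. Suppose that $\Psi>0$ and $|\psi_e|\le\Psi$ in $B_{|y_0|+1}\times[\tau-1,\tau]$. Then
$$|\nu\cdot e|\le C\,\Psi\,(y_0\cdot\nu).$$
\end{lemma}

\begin{proof}
The function
$$v(x,s)=(1-s)\,w\Big(\frac x{\sqrt{1-s}},\,\tau-\log(1-s)\Big)$$
solves $v_s=\Delta v-\chi_{\{v>0\}}$ and is uniformly bounded for $-2\le s\le0$. So it is uniformly H\"older continuous in $\R^n\times[-1,0]$. Since $v(y_0,0)=0$, there is $r\in(0,1)$, independent of $\tau$ and $y_0$, with $v\le\frac14$ in $Q=B_r(y_0)\times[-r^2,0]$. By Proposition \ref{conv}, $v(x-y_0,s)\ge\frac34$ for $(x,s)\in Q$. The concavity of $\log v(\cdot,s)$ therefore gives
$$-y_0\cdot\D v(x,s)\ge v(x,s)\log\frac{v(x-y_0,s)}{v(x,s)}\ge v(x,s)\qquad\text{in }Q\cap\{v>0\}.$$
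Also $|\p_ev|\le2\Psi$ in $Q$. Set
$$\xi=-y_0\pm\frac{r^2}{8(2n+1)\Psi}\,e.$$
Then $\xi\cdot\D v-v\ge-\frac{r^2}{4(2n+1)}$ in $Q$.

For $x_1\in B_{r/2}(y_0)\cap D(\tau)$, the function
$$h=\xi\cdot\D v-v+\frac{|x-x_1|^2-s}{2n+1}$$
solves the heat equation in $\{v>0\}$. It is nonnegative where $v=0$, and on the parabolic boundary of $B_{r/2}(x_1)\times(-r^2/4,0]$. Hence $h(x_1,0)\ge0$, and so $\xi\cdot\D v(x_1,0)\ge0$.

Thus $v(\cdot,0)$ is nondecreasing in the direction $\xi$ in $B_{r/2}(y_0)$. It follows that $y_0+\e\xi\in\overline{D(\tau)}$ for small $\e>0$, and therefore $\xi\cdot\nu\le0$. Using both signs, we obtain the lemma.
\end{proof}

\begin{proposition}\label{qzero}
If $q=0$, then $4(\log\tau)\,\al(\tau)\to I$.
\end{proposition}

\begin{proof}
(i) Let $R=R(\tau)$ be the distance from the origin to $\p D(\tau)$. By Proposition \ref{profile}, $R^2\Lambda\to1$. On $\p D(\tau)$ we consider the positive measure
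$$d\omega=(y\cdot\nu)\rho\,dS=(4\pi)^{-n/2}|y|^n\exp(-|y|^2/4)\,d\theta,\qquad\theta=y/|y|\in\mathbb S^{n-1}.$$
By \eqref{flux} and \eqref{ode}, its total mass is
$$J=-4(\tr\al)'=\frac12\int_{\R^n\setminus D(\tau)}(|y|^2-2n)\,d\mu.$$
The complement of $D(\tau)$ misses $B_R$ and, by convexity, contains a half-space at distance $R$ from the origin. Hence, for fixed $j\geq0$ and $\delta>0$, and for large $\tau$,
\begin{equation}\label{omega}
\begin{gathered}
J\ge\exp(-R^2/4),\qquad\int|y|^j\,d\omega\le C_jR^{n+j}\exp(-R^2/4),\\
\int_{\{|y|\ge(1+\delta)R\}}|y|^j\,d\omega=o(J).
\end{gathered}
\end{equation}

(ii) By \eqref{dom} and \eqref{neutral}, $\|\psi_e\|\le C|\al(\tau)e|$ on $[\tau-1,\tau]$. So \eqref{poly} and Lemma \ref{normal} give
\begin{equation}\label{rough}
|\nu\cdot e|\le C|\al e|\,|y|^m\,(y\cdot\nu)\qquad\text{on }\p D(\tau).
\end{equation}
With \eqref{flux} and \eqref{omega}, this implies $|\al'e|\le\Lambda|\al e|$ for large $\tau$. By \eqref{slow} and Gronwall's inequality,
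$$|\al(\tau')e|\le2|\al(\tau)e|\qquad\text{for }0\le\tau-\tau'\le1+2\log R.$$
We now apply \eqref{dom}, where $\gamma=0$, and \eqref{mehler} with $s=2\log R$. They give $|\psi_e|\le CR|\al(\tau)e|$ in $B_{2R+1}\times[\tau-1,\tau]$. Therefore Lemma \ref{normal} improves \eqref{rough} to
$$|\nu\cdot e|\le CR|\al e|\,(y\cdot\nu)\qquad\text{on }\p D(\tau)\cap B_{2R}.$$
We insert this in \eqref{flux}, and use \eqref{rough} and \eqref{omega} outside $B_{2R}$. The result is
\begin{equation}\label{key}
|\al'(e,e)|\le C|\al e|\Big(R\int|y\cdot e|\,d\omega+o(J)\Big).
\end{equation}

(iii) Fix $0<\eta<1$. Consider the times at which $\lambda\le(1-\eta)\Lambda$, and let $\al e=\lambda e$. For $y\in\p D(\tau)$ with $|y|\le(1+\delta)R$, \eqref{parab} gives
$$1-o(1)\le\al(y,y)\le\Lambda\big(|y|^2-\eta(y\cdot e)^2\big).$$
Hence $\eta(y\cdot e)^2\le(2\delta+\delta^2+o(1))R^2$. Since $\delta$ is arbitrary, \eqref{omega} shows that $\int|y\cdot e|\,d\omega=o(RJ)$.

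At a.e.\ time both $\al$ and $\lambda$ are differentiable, and then $\lambda'=\al'(e,e)$. At the times under consideration, \eqref{key} thus gives
$$|(\log\lambda)'|=o(R^2J),\qquad\text{whereas}\qquad-(\log\tr\al)'=\frac J{4\tr\al}\ge\frac{R^2J}{5n}.$$
Let $\vartheta=\lambda/\tr\al\le1/n$. If $\vartheta<(1-\eta)/n$, then $\lambda\le(1-\eta)\Lambda$. So for a.e.\ large $\tau$,
$$\vartheta<\frac{1-\eta}n\quad\Longrightarrow\quad(\log\vartheta)'\ge-\frac12(\log\tr\al)'>0.$$
Since $\log\tr\al\to-\infty$, the ratio $\vartheta$ reaches $(1-\eta)/n$ and never falls below it afterwards. As $\eta$ is arbitrary, $\vartheta\to1/n$. This means that $R^2\al\to I$.

(iv) Let $X=\frac n{4\tr\al}=(1+o(1))R^2/4$. By \eqref{omega},
$$X'=\frac{nJ}{16(\tr\al)^2}=\exp\big(-(1+o(1))X\big).$$
For each $\delta\in(0,1)$ and a.e.\ large $\tau$, we get $\big(\exp((1-\delta)X)\big)'\le1\le\big(\exp((1+\delta)X)\big)'$. Hence $X/\log\tau\to1$, that is, $R^2/(4\log\tau)\to1$.
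\end{proof}

\subsection{The shape of the positivity set}

\begin{theorem}[Extinction at a round point]\label{main}
Let $n\ge1$ and $0\le q<1$, and assume $(H1)$ and $(H2)$. Let $u$ be the solution of \eqref{eq}, let $T$ be its extinction time, and let $r(t)$ be given by \eqref{radius}. Then $u$ has exactly one extinction point $a$, and $a\in\Omega$. The sets $\{u(\cdot,t)>0\}$ are convex, and for every $\delta\in(0,1)$ there is $t_\delta<T$ such that
$$B_{(1-\delta)r(t)}(a)\subset\{u(\cdot,t)>0\}\subset B_{(1+\delta)r(t)}(a)\qquad\text{for }t_\delta<t<T.$$
Moreover, \eqref{limit} holds as $t\to T$.
\end{theorem}

\begin{proof}
Convexity follows from Lemma \ref{logc}. Let $a$ be the extinction point fixed above, which lies in $\Omega$ by Proposition \ref{conv}. Put $\bar R=r(t)/\sqrt{T-t}$. By Propositions \ref{qpos} and \ref{qzero}, $\bar R^2\al\to I$. So Proposition \ref{profile} gives
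$$w(\bar Rz,\tau)\to(1-|z|^2)_+^\be\qquad\text{uniformly for }|z|\le2.$$
It also shows that $w(\cdot,\tau)=0$ on $\p B_{(1+\delta)\bar R}$ for large $\tau$. The set $D(\tau)$ is convex and contains the origin, so
$$B_{(1-\delta)\bar R}\subset D(\tau)\subset B_{(1+\delta)\bar R}.$$
This proves the two inclusions and \eqref{limit}. Since $r(t)\to0$, there is no other extinction point.
\end{proof}

\begin{corollary}[Depletion time]
Let $t(x)=\sup\{t:u(x,t)>0\}$. Then, as $x\to a$,
$$T-t(x)=(1+o(1))\begin{cases}
\dfrac{(1-q)\,|x-a|^2}{8q\,\big|\log|x-a|\big|}&\text{if }0<q<1,\\[12pt]
\dfrac{|x-a|^2}{4\log\big|\log|x-a|\big|}&\text{if }q=0.
\end{cases}$$
\end{corollary}

\begin{proof}
By Theorem \ref{main}, $t(x)<T$ for $x\ne a$. Moreover $t(x)\to T$ and $|x-a|/r(t(x))\to1$ as $x\to a$. It remains to invert \eqref{radius}.
\end{proof}

\begin{thebibliography}{CMM}

\bibitem[BL]{BL} H. J. Brascamp and E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.

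\bibitem[C]{C} L. A. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998), 383--402.

\bibitem[CMM]{CMM} X.-Y. Chen, H. Matano and M. Mimura, \emph{Finite-point extinction and continuity of interfaces in a nonlinear diffusion equation with strong absorption}, J. Reine Angew. Math. 459 (1995), 1--36.

\bibitem[CG]{CG} J. Crank and R. S. Gupta, \emph{A moving boundary problem arising from the diffusion of oxygen in absorbing tissue}, J. Inst. Math. Appl. 10 (1972), 19--33.

\bibitem[EKM]{EKM} M. Engelstein, I. Kim and S. Munoz, \emph{Regularity of the free boundary for the supercooled Stefan problem in arbitrary dimensions}, arXiv:2512.10136.

\bibitem[FK]{FK} S. Filippas and R. V. Kohn, \emph{Refined asymptotics for the blowup of $u_t-\Delta u=u^p$}, Comm. Pure Appl. Math. 45 (1992), 821--869.

\bibitem[FL]{FL} S. Filippas and W. Liu, \emph{On the blowup of multidimensional semilinear heat equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993), 313--344.

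\bibitem[FH]{FH} A. Friedman and M. A. Herrero, \emph{Extinction properties of semilinear heat equations with strong absorption}, J. Math. Anal. Appl. 124 (1987), 530--546.

\bibitem[GK]{GK} Y. Giga and R. V. Kohn, \emph{Characterizing blowup using similarity variables}, Indiana Univ. Math. J. 36 (1987), 1--40.

\bibitem[HV1]{HV1} M. A. Herrero and J. J. L. Vel\'azquez, \emph{Approaching an extinction point in one-dimensional semilinear heat equations with strong absorption}, J. Math. Anal. Appl. 170 (1992), 353--381.

\bibitem[HV2]{HV2} M. A. Herrero and J. J. L. Vel\'azquez, \emph{Singularity formation in the one-dimensional supercooled Stefan problem}, European J. Appl. Math. 7 (1996), 119--150.

\bibitem[H]{H} G. Huisken, \emph{Flow by mean curvature of convex surfaces into spheres}, J. Differential Geom. 20 (1984), 237--266.

\bibitem[KM]{KM} T. Kato and K. Masuda, \emph{Trotter's product formula for nonlinear semigroups generated by the subdifferentials of convex functionals}, J. Math. Soc. Japan 30 (1978), 169--178.

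\bibitem[KL]{KL} S. Kim and K.-A. Lee, \emph{Asymptotic behavior in degenerate parabolic fully nonlinear equations and its application to elliptic eigenvalue problems}, J. Differential Equations 254 (2013), 3259--3306.

\bibitem[LV]{LV} K.-A. Lee and J. L. V\'azquez, \emph{Parabolic approach to nonlinear elliptic eigenvalue problems}, Adv. Math. 219 (2008), 2006--2028.

\bibitem[Lb]{Lb} G. M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.

\bibitem[Li]{Li} P.-L. Lions, \emph{Two geometrical properties of solutions of semilinear problems}, Applicable Anal. 12 (1981), 267--272.

\bibitem[LMZ]{LMZ} H. Liu, S. Munoz and Z. Zhao, \emph{Singularity formation and self-shrinkers for the parabolic Bernoulli problem}, arXiv:2608.22574.

\bibitem[MZ]{MZ} F. Merle and H. Zaag, \emph{Optimal estimates for blowup rate and behavior for nonlinear heat equations}, Comm. Pure Appl. Math. 51 (1998), 139--196.

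\bibitem[N]{N} E. Nelson, \emph{The free Markoff field}, J. Funct. Anal. 12 (1973), 211--227.

\bibitem[S]{S} S. Salsa, \emph{Some properties of nonnegative solutions of parabolic differential operators}, Ann. Mat. Pura Appl. 128 (1981), 193--206.

\end{thebibliography}

\end{document}
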